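\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cO{{\mathcal O}}
\newcommand\cX{{\mathcal X}}
\newcommand\bF{{\mathbb F}}
\newcommand\bG{{\mathbb G}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bZ{{\mathbb Z}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
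\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\title[The minimal class on $\cA_6$]{The minimal class on $\cA_6$ via supersingular abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary 14K10, 14C25; Secondary 14G17, 14H40, 14C30}
\keywords{Integral Hodge conjecture, abelian varieties, Moret-Bailly families, Prym--Tyurin varieties, algebraic cycles}

\begin{abstract}
We give a short proof that a multiple $m\cdot\Theta^5/5!$ of the minimal curve class on a very general principally polarized abelian $6$-fold is algebraic exactly when $6$ divides $m$. The lower bound comes from a family of supersingular abelian varieties over projective space. It uses no matroids, no degenerations to the boundary of $\cA_g$, and no computer.
\end{abstract}

\maketitle

\section{Introduction}

This note reproves the main theorem of \cite{A6}, without the reduction to regular matroids on which the earlier proofs rest.

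Let $(X,\Theta)\in\cA_g$ be a very general complex principally polarized abelian variety, with minimal curve class
$$\theta\coloneqq\Theta^{g-1}/(g-1)!\in H^{2g-2}(X,\bZ).$$
Write $N_g$ for the least positive integer such that $N_g\cdot\theta$ is the class of an algebraic cycle. Upper bounds for $N_g$ come from constructions of curves. For $g\leq 3$ the variety $X$ is a Jacobian, so $N_g=1$. For $g=4,5$ it is a Prym variety, by Wirtinger, so $N_g\mid 2$. For $g=6$, Alexeev--Donagi--Farkas--Izadi--Ortega \cite{ADFIO} showed that it is one of the Prym--Tyurin varieties of Kanev \cite{kanev}, so $N_6\mid 6$. Engel, de Gaay Fortman and Schreieder \cite{EGFS,A6} proved that all of these bounds are sharp:
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$g$ & $1,2,3$ & $4,5$ & $6$\\
\hline
construction & Jacobian & Prym & Prym--Tyurin\\
\hline
$N_g$ & $1$ & $2$ & $6$\\
\hline
\end{tabular}
\end{center}

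\begin{theorem}[\cite{A6}]\label{main}
For a very general $(X,\Theta)\in\cA_6$, the least positive integer $N_6$ such that $N_6\cdot\Theta^5/5!$ is algebraic equals $6$.
\end{theorem}

As in \cite{A6}, we quote the upper bound from \cite{ADFIO}. The issue is to show that $2$ and $3$ divide $N_6$. We treat both primes at once, by giving a new proof of the following statement, which is the case of curve classes in a theorem of Engel--Schreieder.

\begin{theorem}[{\cite[Thm.~1.1]{ES}}]\label{lower}
If $p$ is prime and $g\geq 2p$, then $p\mid N_g$.
\end{theorem}

The earlier proofs have two parts. The first is the main work of \cite{EGFS}, a paper of some sixty pages. It uses multivariable Mumford degenerations to reduce the problem to linear equations attached to the graphic matroid of the complete graph $K_{2p+1}$. The second part is to analyze these equations. For $p=3$ this was done in \cite{A6} by computing the rank of a matrix with about three million rows, and for all $p$ it was done by hand in \cite{ES}.

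We replace both parts by a specialization to characteristic $p$. Suppose that $p\nmid N_g$. Then $X$ is a factor of a product of Jacobians, up to an isogeny of degree prime to $p$. Curves have no coherent cohomology above degree one. It follows that, for a family $\pi\colon X\to B$ in characteristic $p$, the term $R^1\pi_*\cO_X[-1]$ splits off $R\pi_*\cO_X$ after a proper surjective base change (Proposition \ref{split}). We then write down a supersingular family over $\bP^p$ for which $R\pi_*\cO_X$ is an explicit complex (Proposition \ref{model}). The obstruction to splitting maps to a nonzero class in $H^p(\bP^p,\cO(-p-2))$, and Frobenius shows that no proper cover kills such a class (Lemma \ref{inject}).

Several of the ingredients are known. The relation between the minimal class and factors of Jacobians is classical, see \cite{BdGF,voisin}, and is also the starting point of \cite{EGFS}. The plan of obtaining a formality statement on an alteration and then descending it appears, for matroidal degenerations, in the revised version of \cite{EGFS}. Our family is a higher-dimensional version of the pencils of Moret-Bailly \cite{MB}; see \cite{LO,RS} for others. Lemma \ref{inject} is a special case of results of Bhatt \cite{bhatt}, and we prove it by Hochster's Frobenius argument \cite{hochster}. Nonsplit extensions in degree $p$ in the cohomology of abelian schemes, with a group action in place of a projective base, were studied by Petrov \cite{petrov}. To our knowledge, such extensions have not previously been used to bound $N_g$.

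Like the matroidal method, ours detects primes but not their powers, and it is not known to find every prime. For instance, $5$ divides $N_{10}$ but not $N_6$.

\begin{question}
What is the least $g$ for which $5\mid N_g$?
\end{question}

\section{Abelian schemes and their splittings}\label{gen}

Throughout, $p$ is a prime, $k=\overline{\bF}_p$, and all base schemes are noetherian. A \emph{subbundle} of a vector bundle is a subsheaf which is locally a direct summand.

\subsection{Splittings and the minimal class}

\begin{definition}
A \emph{splitting} of an abelian scheme $\pi\colon X\to B$ is a morphism
$$R\pi_*\cO_X\longrightarrow R^1\pi_*\cO_X[-1]$$
in the derived category of $B$ which induces the identity on $\cH^1$.
\end{definition}

We use the following standard results.

\begin{fact}\label{facts}
\leavevmode
\begin{enumerate}
\item For $n\geq 3$, principally polarized abelian schemes of relative dimension $g$ with a level-$n$ structure have a fine moduli scheme $\cA_{g,n}$, smooth and of finite type over $\bZ[1/n]$. See \cite[Ch.~7]{MFK} and \cite[Ch.~I, \S4]{FC}.
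\item Let $S$ be an integral scheme of finite type over $\bZ$, and let finitely many smooth $3$-pointed curves be given over a finitely generated extension $M$ of its function field. After replacing $M$ by a finite extension, there is a proper surjection $S'\to S$, with $S'$ normal and integral with function field $M$, such that the curves extend to stable pointed curves over $S'$. This follows from the properness of the moduli of stable pointed curves, see \cite[2.24 and 4.17]{dJ}.
\item If $\rho\colon\cC\to S$ is a stable pointed curve, then $\Pic^0(\cC/S)$ is a semi-abelian scheme with Lie algebra $R^1\rho_*\cO_\cC$. See \cite[9.4/1 and 8.4/1]{BLR}.
\item Over a normal integral base, a homomorphism between the generic fibers of two semi-abelian schemes extends uniquely to the whole base. See \cite[Ch.~I, Prop.~2.7]{FC}.
\end{enumerate}
\end{fact}

\begin{proposition}\label{split}
Suppose that $p\nmid N_g$. Let $B$ be a connected $k$-scheme of finite type. Let $X\to B$ be a principally polarized abelian scheme of relative dimension $g$, with a level-$n$ structure for some $n\geq3$ prime to $p$. Then there is a proper surjection $B'\to B$ such that $X_{B'}\to B'$ admits a splitting.
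\end{proposition}

\begin{proof}
Put $m=N_g$. Let $S$ be the connected component of $\cA_{g,n}$ to which $B$ maps, and let $\cX\to S$ be the universal family. By Fact \ref{facts}(1), $S$ is integral and its generic point has characteristic zero. Choose a very general complex point of $S$. It lies over the generic point, and on its fiber $Y$ we have
$$m\cdot\theta=\sum_i n_i\, f_{i*}[C_i]$$
for some integers $n_i$ and maps $f_i\colon C_i\to Y$ from smooth connected projective curves.

Let $a_i=f_i^*\colon Y^\vee\to\Pic^0(C_i)$, and let $\lambda_i$ be the principal polarization of $\Pic^0(C_i)$. The homomorphism $\psi=\sum_i n_i\,a_i^\vee\lambda_i a_i\colon Y^\vee\to Y$ corresponds to the alternating form
$$(\alpha,\beta)\longmapsto\sum_i n_i\int_{C_i}f_i^*(\alpha\cup\beta)=m\int_Y\alpha\cup\beta\cup\theta$$
on $H_1(Y^\vee,\bZ)=H^1(Y,\bZ)$. Since $\Theta$ is principal, this is $m$ times a unimodular form. Hence $\psi=m\psi_0$ for an isomorphism $\psi_0$. The homomorphisms $b_i\coloneqq n_i\psi_0^{-1}a_i^\vee\lambda_i\colon\Pic^0(C_i)\to Y^\vee$ then satisfy
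\begin{equation}\label{sum}
\sum_i b_i\circ a_i=m\cdot{\rm id}.
\end{equation}

Mark three points on each $C_i$. The pointed curves and the maps $a_i,b_i$ are defined over a finitely generated extension of the function field of $S$. By Fact \ref{facts}(2)--(4), there is a proper surjection $S'\to S$, with $S'$ normal and integral, over which they extend to stable pointed curves $\cC_i$ and homomorphisms
$$a_i\colon\cX_{S'}^\vee\to\Pic^0(\cC_i/S'),\qquad b_i\colon\Pic^0(\cC_i/S')\to\cX_{S'}^\vee$$
satisfying \eqref{sum}.

The extended $a_i$ is still pullback along a morphism. Indeed, $a_i$ is given by a line bundle on $\cC_i\times_{S'}\cX^\vee_{S'}$, trivial along the first marked section of $\cC_i$ and along the zero section of $\cX^\vee_{S'}$. This line bundle defines a map $h_i\colon\cC_i\to\Pic(\cX^\vee_{S'}/S')$ which sends the first marked section to zero. The fibers of $\cC_i$ are connected, so $h_i$ lands in $\cX_{S'}^{\vee\vee}=\cX_{S'}$. By construction $a_i=h_i^*$.

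Now pull everything back to $B'\coloneqq B\times_SS'$, which is proper and surjective over $B$. Write $\pi\colon X_{B'}\to B'$ and $\rho_i\colon\cC_{i,B'}\to B'$ for the projections. The $\rho_i$ have relative dimension one, so there are truncation maps $R\rho_{i*}\cO\to R^1\rho_{i*}\cO[-1]$. Using $\Lie X_{B'}^\vee=R^1\pi_*\cO$, we form the composition
$$R\pi_*\cO\xrightarrow{(h_i^*)}\bigoplus_iR\rho_{i*}\cO\longrightarrow\bigoplus_iR^1\rho_{i*}\cO[-1]\xrightarrow{\sum\Lie(b_i)}R^1\pi_*\cO[-1].$$
On $\cH^1$ it induces $\sum_i\Lie(b_i)\circ\Lie(a_i)=m$. Dividing by $m\in k^*$ gives a splitting.
\end{proof}

\subsection{Truncated Koszul complexes}

Let $B$ be a $k$-scheme and let $W$ be a subbundle of a vector bundle $F$ on $B$. Consider the graded algebra
$$T(W)\coloneqq\Sym(W)/(w^p : w\in W).$$

\begin{definition}
Let $K(W,F)$ be the complex with term $T(W)\otimes\Lambda^iF$ in degree $i$, and with differential
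$$d(w_1\cdots w_r\otimes\omega)=\sum_j w_1\cdots\widehat{w_j}\cdots w_r\otimes(w_j\wedge\omega).$$
We give $T^r(W)\otimes\Lambda^iF$ the \emph{weight} $r+i$. The differential preserves weights, and we denote the direct summand of weight $p$ by
$$K_p(W,F)=\big[\,T^p(W)\to T^{p-1}(W)\otimes F\to\cdots\to\Lambda^pF\,\big].$$
\end{definition}

These complexes commute with base change. They are also functorial for linear maps $\varphi\colon F\to F'$ with $\varphi(W)\subset W'$.

\begin{lemma}\label{coh}
The cohomology sheaves of $K_p(W,F)$ are locally free, commute with base change, and vanish outside degrees $1$ and $p$. We have $\cH^p=\Lambda^p(F/W)$. If $W$ is a line bundle, then $\cH^1=W^{\otimes p}$.
\end{lemma}

\begin{proof}
Locally, choose a basis $w_1,\dots,w_r$ of $W$ and a complement $Q$ of $W$ in $F$. Then $K(W,F)$ is the tensor product of $\Lambda^\bullet Q$, with zero differential, and the de Rham complexes
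$$\cO_B[w_j]/(w_j^p)\longrightarrow\cO_B[w_j]/(w_j^p)\cdot dw_j.$$
Such a de Rham complex is the direct sum of a contractible complex, the line spanned by $1$ (weight $0$), and the line spanned by $w_j^{p-1}dw_j$ (weight $p$). So $K_p(W,F)$ is locally the direct sum of a contractible complex and
$$\Big(\bigoplus_j\cO_B\cdot w_j^{p-1}dw_j\Big)[-1]\ \oplus\ \Lambda^pQ[-p].$$
Globally, $\cH^p$ is the cokernel of $W\otimes\Lambda^{p-1}F\to\Lambda^pF$, which is $\Lambda^p(F/W)$. If $W$ has rank one, then $T^p(W)=0$ and $\cH^1$ is the subsheaf $W^{\otimes(p-1)}\otimes W$ of $W^{\otimes(p-1)}\otimes F$.
\end{proof}

\begin{definition}
The \emph{obstruction class} $\kappa(W,F)\in\Ext^p(\Lambda^p(F/W),\cH^1)$ is the last map in the truncation triangle
\begin{equation}\label{triangle}
\cH^1[-1]\longrightarrow K_p(W,F)\longrightarrow\Lambda^p(F/W)[-p]\longrightarrow\cH^1 .
\end{equation}
\end{definition}

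By Lemma \ref{coh}, this class commutes with base change. A map $\varphi$ as above induces a morphism between the triangles \eqref{triangle}, whence:

\begin{corollary}\label{natural}
If $\varphi$ induces an isomorphism $F/W\simeq F'/W'$ and $\kappa(W,F)=0$, then $\kappa(W',F')=0$.
\end{corollary}

\subsection{Supersingular families}

Fix a supersingular elliptic curve $E$ over $k$, and identify its Frobenius kernel with $\alpha_p=\Spec k[u]/(u^p)$. Let $V$ be the vector space spanned by the coordinates $u_1,\dots,u_g$ of $\alpha_p^g\subset E^g$, so that $\alpha_p^g=\Spec T(V)$. For a $k$-scheme $B$, put $V_B=V\otimes\cO_B$.

\begin{definition}
For a subbundle $W\subset V_B$, let $G_W\subset\alpha_p^g\times B$ be the subgroup scheme on which the linear forms in $W$ vanish. It is finite and locally free of order $p^{g-{\rm rank}\,W}$. We define the abelian scheme
$$\pi\colon X_W\coloneqq(E^g\times B)/G_W\longrightarrow B.$$
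\end{definition}

This construction commutes with base change. For $n$ prime to $p$, the quotient map $q\colon E^g\times B\to X_W$ is an isomorphism on $n$-torsion, so $X_W$ has a level-$n$ structure.

\begin{proposition}\label{model}
We have $R\pi_*\cO_{X_W}\simeq K(W,V_B)$ in the derived category of $B$.
\end{proposition}

\begin{proof}
Cover $E$ by two affine open sets $U',U''$, and consider the \v Cech complex
$$C=\big[\,\cO(U')\oplus\cO(U'')\to\cO(U'\cap U'')\,\big].$$
The infinitesimal group $\alpha_p$ preserves every open subset of $E$, so it acts on $C$ by translation. Representations of $\alpha_p$ are the same as modules over $A=k[D]/(D^p)$. The regular representation $k[u]/(u^p)$, with $D=\partial/\partial u$, is free of rank one.

For every affine open $U\subset E$, the $A$-module $\cO(U)$ is free. Indeed, freeness is the condition $\ker D={\rm im}\,D^{p-1}$. It can be checked after a faithfully flat base change of $U/\alpha_p$ which trivializes the torsor $U\to U/\alpha_p$, and it holds for a trivial torsor.

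Since $A$ is an Artinian local ring, $C$ is the direct sum of a contractible complex and a complex $P^0\to P^1$ of free modules whose differential vanishes modulo $D$. The kernel of this differential contains $D^{p-1}P^0$, and its cokernel surjects onto $P^1/DP^1$. Both $H^0(E,\cO_E)$ and $H^1(E,\cO_E)$ are one-dimensional. Hence $P^0$ and $P^1$ have rank one, and the differential is a unit times $D$. In other words, $C$ is $\alpha_p$-equivariantly homotopy equivalent to the de Rham complex $k[u]/(u^p)\to k[u]/(u^p)\cdot du$. Taking tensor products gives an $\alpha_p^g$-equivariant homotopy equivalence
\begin{equation}\label{homotopy}
C^{\otimes g}\otimes\cO_B\ \simeq\ K(V_B,V_B)=T(V_B)\otimes\Lambda^\bullet V_B,
\end{equation}
where $\alpha_p^g$ acts by translation on $T(V_B)$ and trivially on $\Lambda^\bullet V_B$.

We now take $G_W$-invariants. This is an additive functor, so it preserves homotopy equivalences. The map $q$ is a homeomorphism, with $\cO_{X_W}=(q_*\cO)^{G_W}$, and it sends each open set $U_1\times\dots\times U_g\times B$ with $U_j\in\{U',U'',U'\cap U''\}$ to an open set which is affine over $B$. So the invariants of the left side of \eqref{homotopy} form the iterated Mayer--Vietoris complex of $\cO_{X_W}$ for these open sets, which computes $R\pi_*\cO_{X_W}$. On the right side we have $T(V_B)^{G_W}=T(W)$, as one sees by locally extending a basis of $W$ to a basis of $V_B$. So the invariants form $K(W,V_B)$.
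\end{proof}

\begin{corollary}\label{vanish}
If $X_W\to B$ admits a splitting, then $\kappa(W,V_B)=0$.
\end{corollary}

\begin{proof}
Restrict the splitting to the summand $K_p(W,V_B)$, and project to the weight $p$ part of $\cH^1$. The result is a left inverse to the first map of \eqref{triangle}.
\end{proof}

It remains to polarize these families, which we do following Moret-Bailly \cite{MB}. When $g=2h$, we equip $V$ with the symplectic form for which the pairs $(u_{2i-1},u_{2i})$ span $h$ orthogonal hyperbolic planes.

\begin{lemma}\label{polarize}
If $g=2h$ and $W\subset V_B$ is Lagrangian, then $X_W$ admits a principal polarization.
\end{lemma}

\begin{proof}
The ring $\End(E)\otimes\bZ_p$ is the maximal order of the quaternion division algebra over $\bQ_p$, so its reduced norm takes every value in $\bZ_p$. Hence some $\gamma\in\End(E)$ has degree $p(pc-1)$ for an integer $c\geq1$. The Hermitian matrix
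$$\begin{pmatrix}p&\gamma\\ \gamma^\vee&pc\end{pmatrix}$$
is positive definite of determinant $p$, so it defines a polarization of $E^2$ whose kernel has order $p^2$. All of its entries are inseparable, so this kernel is $\alpha_p^2$. Let $\mu$ be the product polarization on $E^{2h}=(E^2)^h$. Its kernel is $\alpha_p^{2h}$.

For a vector bundle $\cG$ on a $k$-scheme, write $\alpha(\cG)$ for the Frobenius kernel of its total space. The group $\alpha_p$ is its own Cartier dual, and its endomorphisms over any base are the scalars. So bimultiplicative pairings $\alpha(\cG)\times\alpha(\cG)\to\bG_m$ correspond to bilinear forms on $\cG$, compatibly with base change and with restriction to subbundles.

In this way, the commutator pairing of the above polarization of $E^2$ is a bilinear form on $k^2$. It vanishes on every line, because a theta group over a group scheme of prime order is commutative \cite[\S23, Lem.~1]{mumford}. So it is alternating, also for $p=2$. The commutator pairing of $\mu$ is therefore a multiple of the standard symplectic form on $V^\vee$. Now $G_W=\alpha(W^\perp)$, where the annihilator $W^\perp\subset V_B^\vee$ is Lagrangian. Hence the pairing is trivial on $G_W$.

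It follows that $\mu$ descends, as in \cite[\S23]{mumford}. Namely, $\mu=\mu^\vee$ kills $G_W$, so $\mu=q^\vee\circ\nu$ for some $\nu\colon E^{2h}\times B\to X_W^\vee$. The restriction of $\nu$ to $G_W$ takes values in $\ker q^\vee$, the Cartier dual of $G_W$, and is given by the pairing. So it is zero, and $\mu=q^\vee\circ\lambda\circ q$ for some $\lambda\colon X_W\to X_W^\vee$. This is a polarization because $\mu$ is one, and its degree is $p^{2h}/|G_W|^2=1$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

The goal of this section is the following statement.

\begin{theorem}\label{nosplit}
Let $g\geq2p$. There is a subbundle $W\subset V_{\bP^p}$ such that $X_W\to\bP^p_k$ has a principal polarization, but admits no splitting after any proper surjective base change.
\end{theorem}

\subsection{Building the family}\label{sec:family}

Let $x_0,\dots,x_p$ be the homogeneous coordinates on $\bP^p$. Put $F=\cO(1)\oplus\cO^{\oplus p}$, and let $L\simeq\cO(-1)$ be the image of
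$$(x_0^2,x_1,\dots,x_p)\colon\cO(-1)\longrightarrow F.$$
This map vanishes nowhere, so $L$ is a subbundle. Write a local section of $V_{\bP^p}$ as
$$(a,b,c)=\sum_{i=1}^p(a_iu_{2i-1}+b_iu_{2i})+\sum_{j>2p}c_ju_j,$$
and define
$$\varphi\colon V_{\bP^p}\to F,\qquad(a,b,c)\longmapsto\Big(\sum_{i=1}^pa_ix_i,\ b_1,\dots,b_p\Big).$$
Finally, set $W\coloneqq\varphi^{-1}(L)$.

\begin{lemma}\label{family}
The sheaf $W$ is a subbundle, $\varphi$ induces an isomorphism $V_{\bP^p}/W\simeq F/L$, and $X_W$ admits a principal polarization.
\end{lemma}

\begin{proof}
Away from the point $[1:0:\dots:0]$, the map $\varphi$ is surjective. At that point, its image is the summand $k^p$ of the fiber of $F$, which is a complement to the fiber of $L$. So $V_{\bP^p}\to F/L$ is surjective. This proves the first two claims.

The coordinates $c_j$ do not occur in $\varphi$, so $X_W$ is the product of $E^{g-2p}$ with the family for $g=2p$. We may thus assume that $g=2p$. Then $W$ has rank $p$, and its local sections are the pairs $(a,b)$ such that
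$$b_i=tx_i\quad(1\leq i\leq p)\qquad\text{and}\qquad\sum_ia_ix_i=tx_0^2$$
for a local section $t$ of $\cO(-1)$. Two such sections have symplectic product
$$\sum_i(a_ib_i'-a_i'b_i)=t'\cdot tx_0^2-t\cdot t'x_0^2=0.$$
So $W$ is Lagrangian, and Lemma \ref{polarize} applies.
\end{proof}

\subsection{Nonvanishing of the obstruction}

We have $\Lambda^p(F/L)\simeq\cO(2)$ and $L^{\otimes p}\simeq\cO(-p)$. By Lemma \ref{coh}, we may therefore regard $\kappa(L,F)$ as an element of
$$\Ext^p(\cO(2),\cO(-p))=H^p(\bP^p,\cO(-p-2)).$$

\begin{lemma}\label{nonzero}
The class $\kappa(L,F)$ is nonzero.
\end{lemma}

\begin{proof}
Put $K=K_p(L,F)\otimes\cO(-2)$. Twisting \eqref{triangle} by $\cO(-2)$ gives an exact sequence
$$H^p(\bP^p,K)\longrightarrow H^0(\bP^p,\cO)\longrightarrow H^p(\bP^p,\cO(-p-2)),$$
in which $1$ maps to $\kappa(L,F)$. We have $K^0=0$. For $1\leq i\leq p$, the term $K^i=\Lambda^iF\otimes\cO(i-p-2)$ is a sum of line bundles of negative degree, so $H^{p-i}(\bP^p,K^i)=0$. Hence $H^p(\bP^p,K)=0$.
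\end{proof}

\subsection{Proper covers of projective space}

\begin{lemma}\label{inject}
Let $r\geq1$ and let $\tau\colon B'\to\bP^r_k$ be a proper surjection. Then
$$\tau^*\colon H^r(\bP^r,\cO(e))\longrightarrow H^r(B',\tau^*\cO(e))$$
is injective for all $e\in\bZ$.
\end{lemma}

\begin{proof}
The $k[x_0,\dots,x_r]$-module $M=\bigoplus_eH^r(\bP^r,\cO(e))$ has as a basis the \v Cech classes $x_0^{-e_0}\cdots x_r^{-e_r}$ with all $e_i\geq1$. The kernel $M'$ of $\tau^*$ is a graded submodule. It is stable under Frobenius, which raises \v Cech cocycles to the $p$-th power. Suppose that $M'\neq0$. Multiplying a nonzero homogeneous element by a suitable monomial, we find that $M'$ contains $(x_0\cdots x_r)^{-1}$. So it contains $(x_0\cdots x_r)^{-p^j}$ for all $j\geq0$. These classes generate $M$, so $M'=M$.

On the other hand, $Q=R\tau_*\cO_{B'}$ is a perfect complex, and $\tau^*$ is induced by the unit $\cO\to Q$. Since $\tau$ is surjective, the unit is split injective at the generic point of $\bP^r$. So its dual induces a nonzero map of coherent sheaves $\cH^0(Q^\vee)\to\cO$. By Serre vanishing and global generation, the map
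$$H^0(\bP^r,Q^\vee(d))=H^0(\bP^r,\cH^0(Q^\vee)(d))\longrightarrow H^0(\bP^r,\cO(d))$$
is then nonzero for $d\gg0$. It is Serre dual to $\tau^*$ on $H^r(\bP^r,\cO(-d-r-1))$. This contradicts $M'=M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nosplit}]
Take $W$ as in Section \ref{sec:family}. By Lemma \ref{family}, $X_W$ has a principal polarization. Let $\tau\colon B'\to\bP^p$ be a proper surjection, and suppose that the pullback $X_{\tau^*W}$ of $X_W$ admits a splitting. Then $\kappa(\tau^*W,V_{B'})=0$ by Corollary \ref{vanish}. Applying Corollary \ref{natural} to $\tau^*\varphi$, we obtain
$$\tau^*\kappa(L,F)=\kappa(\tau^*L,\tau^*F)=0\quad\text{in }H^p(B',\tau^*\cO(-p-2)).$$
This contradicts Lemmas \ref{nonzero} and \ref{inject}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
The family of Theorem \ref{nosplit} has a level-$n$ structure for every $n$ prime to $p$, and it violates the conclusion of Proposition \ref{split}. Hence $p\mid N_g$.
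\end{proof}

\begin{remark}
The threshold $g\geq2p$ is visible in the construction. The obstruction class is a map out of $\Lambda^p(V_B/W)$, so it can be nonzero only if $W$ has corank at least $p$. A Lagrangian subbundle has corank $g/2$. In particular, for $p=3$ the first example occurs at $g=6$, over the base $\bP^3$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite[Cor.~2]{ADFIO}, every complex principally polarized abelian $6$-fold contains an effective $1$-cycle of class $6\cdot\Theta^5/5!$. So $N_6\mid6$. Theorem \ref{lower}, applied with $p=2$ and $p=3$, gives $6\mid N_6$. Therefore $N_6=6$.
\end{proof}

\end{document}
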